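\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\tom}{\widetilde{\omega}}
\newcommand{\tOm}{\widetilde{\Omega}}
\newcommand{\no}[1]{{:}#1{:}}
\DeclareMathOperator*{\Res}{Res}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Topological recursion for algebraic links]{Topological recursion for the conifold transition of an algebraic link}
\author{Claude}
\date{Autonomous unpublished manuscript}

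\begin{abstract}
We prove all genus mirror symmetry for the conifold transition of every algebraic link, and more generally of every iterated torus link, in arbitrary framing. The B-model is a recursion on a tree of spectral curves. It consists of the Eynard-Orantin residue and one further term, which vanishes in the case of torus knots treated by Fang-Zong. For every other nontrivial framed iterated torus knot, we show that the Eynard-Orantin recursion alone fails on every spectral curve with finitely many ramification points.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Large-$N$ duality predicts that the colored HOMFLY polynomials of a link $K\subset S^3$, the Wilson loops of Chern-Simons theory, count holomorphic curves in $\cX=\cO_{\bP^1}(-1)\oplus\cO_{\bP^1}(-1)$ with boundary on a Lagrangian $L_K$ \cite{OV}. Mirror symmetry asks for a B-model which produces these counts from algebraic curves.

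Diaconescu-Shende-Vafa \cite{DSV} constructed $L_K$ for algebraic $K$. For torus knots they defined open Gromov-Witten invariants by localization. Ekholm-Shende \cite{ES1,ES2,ES3} later defined open invariants for all links and proved the prediction of \cite{OV}. Their invariants are the A-model of this paper.

For the $(P,Q)$ torus knot, framed by the torus on which it lies, Brini-Eynard-Mari\~no \cite{BEM} proposed as B-model the Eynard-Orantin recursion \cite{EO} on
\[
C_q=\{1+U+V+qUV=0\},\qquad X=U^QV^P.
\]
Fang-Zong \cite{FZ} proved that the open Gromov-Witten potentials are, up to sign, $Q^n$ times the part of the Eynard-Orantin potentials which contains only integral powers of $X$. The corresponding statement for HOMFLY polynomials is proved in \cite{BEO}, and \cite{DKPSS} also identifies the fractional powers. Hock-Shadrin \cite{HS} have transferred this recursion to the augmentation curve of the torus knot, as proposed by Gu-Jockers-Klemm-Soroush \cite{GJKS}. There are also mirror theorems for torus knots in lens spaces \cite{YZ} and for several toric branes \cite{FLYZ}. All these geometries have a circle symmetry. A general algebraic link has none, the first example being the knot of the singularity $s\mapsto(s^4,s^6+s^7)$.

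We treat all algebraic links. Such a link is built from the unknot by repeated cabling, and the process is recorded by a tree with a slope function $f$ on its edges. To each edge we attach a compact curve, starting from $C_q$ at the root. These curves carry a natural bidifferential $\omega_{0,2}$. From these data alone, Definition \ref{def:rec} produces forms $\omega_{g,n}$ by a quadratic recursion on $2g-2+n$. Its first term is the Eynard-Orantin residue on $C_q$. Its second term is the integral along the tree, with respect to $df$, of a finite sum of residues. Let $W_{g,n}$ be the primitives of these forms at the leaves.

\begin{theorem*}[Theorem \ref{thm:main}]
Let $K$ be a framed iterated torus link, for example the link of any plane curve singularity with any framing. For all $g\geq0$ and $n\geq1$, and for every distribution of the $n$ boundary circles among the components of $L_K$, the open Gromov-Witten potential $F_{g,n}$ of $(\cX,L_K)$ is the power series expansion of $W_{g,n}$.
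\end{theorem*}

For a torus knot with the torus framing the second term vanishes, and we recover the formula of \cite{FZ} (Remark \ref{rem:torus}). One would like to remove this term in general by a better choice of spectral curve. This is impossible. For any curve and any kernel, the Eynard-Orantin form $\omega_{0,3}$ is a sum, over the ramification points, of products of $1$-forms. Expanding it, discarding powers of the variables and summing over sheets all preserve this shape.

\begin{theorem*}[Theorem \ref{thm:sharp}]
Let $K$ be a nontrivial framed iterated torus knot, and let $q$ be transcendental. Then $F_{0,3}$ is a finite sum of products $a(\eta_1)b(\eta_2,\eta_3)$ if and only if $K$ is a torus knot with the torus framing.
\end{theorem*}

We make no claim about links outside this class, such as hyperbolic ones.

\begin{remark}
The proof uses the theorem of Ekholm-Shende, the cabling formula of skein theory, and the main theorem of \cite{DKPSS}. Several ideas also come from earlier work. The curve and the kernel attached to the first cabling are those of \cite{GJKS,HS}, and Lemma \ref{lem:Y} follows an argument of \cite{HS}. Equation \eqref{eqn:burgers} is the cut-and-join equation, written as a quantum form of the Burgers equation of large-$N$ matrix models \cite{Mat}. Closed formulae for the action of a diagonal operator, such as a twist, on $n$-point functions are in \cite{BDKS}, and forms whose arguments refer to different projections of one curve appear in \cite{ABDKS}. We derive the recursion as a Schwinger-Dyson equation, which is how Dijkgraaf-Vafa \cite{DV} interpret that of Eynard-Orantin.
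\end{remark}

\subsection*{Outline}
Section \ref{sec:links} encodes an iterated torus link by a tree. Section \ref{sec:A} defines the A-model potentials and writes them as correlators on this tree. Section \ref{sec:B} constructs the curves and the recursion. Section \ref{sec:mirror} proves the mirror theorem, and Section \ref{sec:sharp} proves that the second term of the recursion is needed.

\section{Iterated torus links and the resolved conifold}\label{sec:links}

\subsection{The Lagrangian}
Shift the conormal bundle of $K$ off the zero section of $T^*S^3$. It then survives the conifold transition and gives a Lagrangian $L_K\subset\cX$, with one component $S^1\times\mathbb{R}^2$ for each component of $K$. See \cite{DSV,ES1} for the construction.

\subsection{Cabling trees}
A \emph{cabling tree} is a finite tree whose vertices are univalent or trivalent. It is oriented away from one univalent vertex, the root, and the other univalent vertices are the leaves. From now on ``vertex'' means trivalent vertex. A vertex has an incoming edge $e$ and two outgoing edges, the \emph{cable edge} $e'$ and the \emph{core edge} $e''$.

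Let $T=\bigsqcup_e I_e$ be the disjoint union of the closed edges, partially ordered by the orientation. Its least point is the root $o$. A vertex gives three points $v\in I_e$, $v'\in I_{e'}$, $v''\in I_{e''}$, with $v<v'$ and $v<v''$. The tree comes with a \emph{slope} $f:T\to\mathbb{R}$, affine on each edge, such that:
\begin{itemize}
\item $f(o)$ is a positive rational number, and $f$ is an integer at each leaf;
\item at each vertex $f(v')=0$ and $f(v'')=f(v)=P/Q$, with $P,Q$ coprime and $Q\geq1$.
\end{itemize}

We attach a framed knot $K_e$ to each edge. The root edge gets the unknot with zero framing. At a vertex, take a tubular neighborhood of $K_e$ which avoids the other knots constructed so far, with longitude $\lambda$ given by the framing and meridian $\mu$. Let $K_{e'}$ be the curve of class $Q\lambda+P\mu$ on its boundary, framed by this torus, and let $K_{e''}=K_e$. The link of the tree has one component for each leaf $l\in I_e$, namely $K_e$ with its framing changed by $f(l)$. It does not depend on $f(o)$.

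An \emph{iterated torus link} is a sublink of such a link. Every algebraic link is one, by the Puiseux expansion \cite[Appendix to Chapter I]{EN}. The potentials of a sublink are among those of the whole link, so we assume that $K$ is the link of a cabling tree.

\section{Topological A-strings: open invariants as correlators}\label{sec:A}

\subsection{Open Gromov-Witten potentials}
We use the framed HOMFLY skein with $L_+-L_-=(e^{\hbar/2}-e^{-\hbar/2})L_0$, in which a positive curl is a factor $A$. The positive skein of the solid torus is the ring $\Lambda=\bC((\hbar))[p_1,p_2,\dots]$ of symmetric functions, with Schur basis $s_\lambda$. Let $H_{\vec\lambda}(K)$ be the value of $K$ with the component $l$ decorated by $s_{\lambda^l}$.

\begin{theorem}[{Ekholm-Shende \cite[Theorem 1.2]{ES2}}]
For a suitable choice of $4$-chain, and with $A^2$ recording the degree, the skein-valued open Gromov-Witten invariant of $(\cX,L_K)$ is
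$Z=\sum_{\vec\lambda}H_{\vec\lambda}(K)\prod_l s_{\lambda^l}(p^{(l)})$.
\end{theorem}

For leaves $l_1,\dots,l_n$, not necessarily distinct, the \emph{open potential} is
\[
F_{g,n}^{l_1,\dots,l_n}(\eta_1,\dots,\eta_n)=\sum_{k_1,\dots,k_n>0}[\hbar^{2g-2+n}]\,
\frac{\partial^n\log Z}{\partial p^{(l_1)}_{k_1}\cdots\partial p^{(l_n)}_{k_n}}\Big|_{p=0}\ \eta_1^{k_1}\cdots\eta_n^{k_n}.
\]

\subsection{The cabling formula}
For $k>0$ let $\alpha_{-k}=p_k$ and $\alpha_k=k\,\partial/\partial p_k$. The cut-and-join operator
\[
\cK=\frac12\sum_{a,b>0}(\alpha_{-a}\alpha_{-b}\alpha_{a+b}+\alpha_{-a-b}\alpha_a\alpha_b)
\]
multiplies $s_\lambda$ by the sum of the contents of $\lambda$. Let $\Psi_Q$ be the ring homomorphism $p_k\mapsto p_{kQ}$. We use the following facts; see \cite[Theorem 13]{MM}, \cite[Section 3.3]{Mau} and \cite[Section 4]{MS}.
\begin{enumerate}
\item Evaluation on the unknot is the ring homomorphism sending $p_k$ to $(A^k-A^{-k})/(e^{k\hbar/2}-e^{-k\hbar/2})$.
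\item A full twist acts in degree $d$ by $\theta=A^de^{\hbar\cK}$.
\item In the solid torus, the curve $Q\lambda+P\mu$ decorated by $u$, together with the core decorated by $u'$, equals $\theta^{P/Q}\big(\Psi_Q(u)\cdot\theta^{-P/Q}u'\big)$.
\end{enumerate}
Put $q=A^{-2}$. We replace $\theta$ by $e^{\hbar\cK}$, and the evaluation in (1) by
\[
\varepsilon(p_k)=\frac{1-q^k}{e^{k\hbar/2}-e^{-k\hbar/2}}.
\]
All the maps are graded, so this only rescales each $\eta_j$ by a power of $A$. We use this normalization of $F_{g,n}$ throughout. Its coefficients then lie in $\bQ[q]$.

\subsection{Correlators on the tree}
Place operators $O_1,\dots,O_n$ on $\Lambda$ at points $\nu_1,\dots,\nu_n\in T$. Start with $1\in\Lambda$ at each leaf and move towards the root by the following rules.
\begin{itemize}
\item From $\nu'$ down to $\nu$ along an edge, apply $e^{\hbar(f(\nu')-f(\nu))\cK}$.
\item At $\nu_j$ apply $O_j$. Operators at one point are composed as written.
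\item At a vertex apply $\sm(u\otimes u')=\Psi_Q(u)u'$, where $u$ comes from the cable edge and $u'$ from the core edge.
\item At the root apply $\varepsilon_o=\varepsilon\circ e^{\hbar f(o)\cK}$.
\end{itemize}
The result is the correlator $\langle O_1\cdots O_n\rangle$. The cumulants $\langle O_1,\dots,O_n\rangle^c$ are defined by the usual sum over set partitions. If one entry is a product, then with $N=\{1,\dots,n\}$
\begin{equation}\label{eqn:product}
\langle OO',O_N\rangle^c=\langle O,O',O_N\rangle^c+\sum_{I\sqcup I'=N}\langle O,O_I\rangle^c\langle O',O_{I'}\rangle^c .
\end{equation}
By (1)--(3) and the Cauchy identity, with $p_{k_j}$ placed at $l_j$,
\begin{equation}\label{eqn:F}
F_{g,n}^{l_1,\dots,l_n}=\sum_{k_1,\dots,k_n>0}[\hbar^{2g-2+n}]\langle p_{k_1},\dots,p_{k_n}\rangle^c\prod_j\frac{\eta_j^{k_j}}{k_j}.
\end{equation}

\section{The spectral curves of an iterated torus link}\label{sec:B}

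\subsection{Mirror curves}
To each edge $e$ we attach a compact Riemann surface $C_e$, a base point, and meromorphic functions $X_e=e^{x_e}$, $Y_e=e^{y_e}$. At the base point $X_e$ is a local coordinate and $y_e$ vanishes. For $\nu\in I_e$ put $C_\nu=C_e$ and
\[
x_\nu=x_e-f(\nu)y_e,\qquad \eta_\nu=e^{x_\nu},\qquad
\beta_\nu(z_1,z_2)=\frac{d\eta_\nu(z_1)\,d\eta_\nu(z_2)}{(\eta_\nu(z_1)-\eta_\nu(z_2))^2}.
\]
Then $\eta_\nu$ is a local coordinate and $dx_\nu$ is a global meromorphic form.

For the root edge take $\bP^1$, with base point $z=0$ and
\[
X=z,\qquad Y=\frac{1-qz}{1-z}.
\]
This is the compactification of $C_q$, with $U=-X$ and $V=-1/Y$. At a vertex, the core edge inherits the data of $e$. For the cable edge, note that $\eta_v^Q=X_e^QY_e^{-P}$ is meromorphic on $C_e$. For small $c$, the $Q$ solutions of $\eta_v^Q=c$ near the base point form a divisor $D_c$. The divisors contained in fibers of $\eta_v^Q$ form a curve in $\mathrm{Sym}^QC_e$. Let $C_{e'}$ be the normalization of the component containing the $D_c$, with base point $c=0$, and define
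\[
X_{e'}(D_c)=c,\qquad y_{e'}(D_c)=\frac1Q\sum_{w\in D_c}y_e(w).
\]

\begin{lemma}\label{lem:Y}
The functions $X_{e'}$ and $Y_{e'}$ are meromorphic on $C_{e'}$.
\end{lemma}
\begin{proof}
This is clear for $X_{e'}$. Choose integers with $\gamma P+\delta Q=1$. Then $X_e^\gamma Y_e^\delta=\eta_v^\gamma e^{y_e/Q}$. The product of this meromorphic function over $D_c$ is $((-1)^{Q-1}X_{e'})^\gamma\,Y_{e'}$.
\end{proof}

Let $\rho$ be the germ of map $C_e\to C_{e'}$ given by $X_{e'}=\eta_v^Q$. Composing these germs with identity maps, we obtain a germ $\rho:C_\nu\to C_{\nu'}$ whenever $\nu\leq\nu'$. The trace $\rho_*$ is the sum over the points of a divisor. It takes global meromorphic forms to global meromorphic forms, and holomorphic germs to holomorphic germs. We have
\begin{equation}\label{eqn:trace-y}
\rho_*(y_e\,dx_v)=y_{e'}\,dx_{v'}.
\end{equation}

By induction $y_e$ is a power series in $X_e$ over $\bQ[q]$, congruent to $(1-q)X_e/(1-X_e)$ modulo $(1-q)^2$. In Sections \ref{sec:B} and \ref{sec:mirror} we take $q$ generic. In particular no $y_e$ is constant, and $dx_o$ has two simple zeros $P_0,P_1\in\bP^1$.

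\subsection{The fundamental bidifferential}
On the root edge let $B_e=dz_1dz_2/(z_1-z_2)^2$. At a vertex let
\[
B_{e''}=B_e,\qquad B_{e'}=(\rho_*\otimes\rho_*)B_e-(Q-1)\beta_{v'}.
\]
We have $(\rho_*\otimes1)\beta_v=(1\otimes\rho^*)\beta_{v'}$, and this form is meromorphic on $C_{e'}\times C_e$. Hence
\begin{equation}\label{eqn:B}
B_{e'}-\beta_{v'}=(\rho_*\otimes\rho_*)(B_e-\beta_v).
\end{equation}
By induction, $B_e-\beta_\nu$ is holomorphic near the base point for all $\nu\in I_e$.

The arguments of our forms are labeled points $\bz=(\nu,z)$, with $\nu\in T$ and $z\in C_\nu$. Given $\bz_1,\bz_2$, let $\nu\in I_e$ be the greatest lower bound of their labels, and define
\[
\omega_{0,2}(\bz_1,\bz_2)=\begin{cases}
(\rho_*\otimes\rho_*)B_e&\text{if $\nu_1,\nu_2$ are comparable,}\\
(\rho_*\otimes\rho_*)(B_e-\beta_\nu)&\text{otherwise.}
\end{cases}
\]
The traces go from $C_\nu$ to $C_{\nu_1}$ and $C_{\nu_2}$. In the second case one of them passes through the cable edge at $\nu$, so $\omega_{0,2}$ is always meromorphic.

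\subsection{Higher genus invariants from a recursion on the tree}
Put $\omega_{0,1}=0$, $N=\{1,\dots,n\}$, and
\begin{multline*}
\Omega_{g,n}(\bz,\bz';\bz_N)=\omega_{g-1,n+2}(\bz,\bz',\bz_N)\\
+\sum_{g_1+g_2=g,\ I\sqcup I'=N}\omega_{g_1,|I|+1}(\bz,\bz_I)\,\omega_{g_2,|I'|+1}(\bz',\bz_{I'}).
\end{multline*}
For $\bz=(\nu,z)$, the symbol $\omega_{0,2}(\bz,\bz)$ means the restriction of $B_e-\beta_\nu$ to the diagonal. Let $z\mapsto\bar z$ be the local involution of $x_o$ near $P_\sigma$, and let
\[
\sK(\bz_0,z)=\frac{\int_{w=\bar z}^{z}\omega_{0,2}(\bz_0,(o,w))}{2(y(z)-y(\bar z))\,dx_o(z)}.
\]

\begin{definition}\label{def:rec}
For $2g-1+n>0$ and generic $z_0,\dots,z_n$ near the base points, put
\begin{equation}\label{eqn:rec}
\begin{split}
\omega_{g,n+1}(\bz_0,\bz_N)={}&\sum_{\sigma=0}^1\Res_{z\to P_\sigma}\sK(\bz_0,z)\,\Omega_{g,n}((o,z),(o,\bar z);\bz_N)\\
&+\int_Tdf(\nu)\sum_{w\in S_\nu}\Res_{z\to w}\frac{\omega_{0,2}(\bz_0,\bz)\,\Omega_{g,n}(\bz,\bz;\bz_N)}{2\,dx_\nu(z)^2}.
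\end{split}
\end{equation}
In the second line $\bz=(\nu,z)$, and $S_\nu\subset C_\nu$ is the union of the finite sets $\rho^{-1}(z_j)$ over all $0\leq j\leq n$ with $\nu<\nu_j$.
\end{definition}

We will show that each step yields the germ of a global meromorphic form, so that the next step is defined. When the labels are leaves $l_1,\dots,l_n$, we use the coordinates $\eta_j=\eta_{l_j}(z_j)$ and define the \emph{B-model potentials}
\begin{gather*}
W_{0,1}=\int_0^{\eta_1}y\,dx_{l_1},\qquad
W_{0,2}=\int_0^{\eta_1}\!\int_0^{\eta_2}(\omega_{0,2}-\delta_{l_1l_2}\beta_{l_1}),\\
W_{g,n}=\int_0^{\eta_1}\!\cdots\int_0^{\eta_n}\omega_{g,n}\quad(2g-2+n>0).
\end{gather*}

If all labels equal $o$, every $S_\nu$ is empty. Then \eqref{eqn:rec} is the Eynard-Orantin recursion for $(\bP^1,x_o,y)$, and we write $\omega^{EO}_{g,n}$ for its output. The following is \cite[Theorem 2.7]{DKPSS}, in the form given in Section 2.5 there, with $z$ rescaled by $A$.

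\begin{theorem}[Dunin-Barkowski--Kazarian--Popolitov--Shadrin--Sleptsov]\label{thm:DKPSS}
Let $q$ be generic and $2g-2+n>0$. With all operators placed at $o$, the expansion of $\omega^{EO}_{g,n}$ at the base point is
\[
\sum_{k_1,\dots,k_n>0}[\hbar^{2g-2+n}]\langle p_{k_1},\dots,p_{k_n}\rangle^c\prod_j\eta_o(z_j)^{k_j}dx_o(z_j).
\]
\end{theorem}

\section{Mirror symmetry for the open invariants of $L_K$}\label{sec:mirror}

We extend the A-model to arbitrary labels, show that the extended invariants are expansions of meromorphic forms, and then verify \eqref{eqn:rec} for these forms.

\subsection{Currents}
A \emph{test germ} on $C_\nu$ is a germ of meromorphic function at the base point. Residues with no location indicated are taken there. For $\nu\in I_e$ and a test germ $h$, put
\[
J_\nu=\Big(\sum_{k\neq0}\alpha_{-k}\eta_\nu^k-\frac{y_e}{\hbar}\Big)dx_\nu,\qquad J_\nu[h]=\Res\,hJ_\nu .
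\]
Only finitely many $p_k$ occur in $J_\nu[h]$, so it is an operator on $\Lambda$. It depends only on $h$ modulo constants, and it kills $1$ if $h$ is holomorphic. The commutator of $J_\nu[h]$ and $J_\nu[h']$ is the scalar $\Res h'dh$. Normal ordering moves the $\alpha_k$ with $k>0$ to the right. We write $h_+$ and $h_-$ for the parts of $h$ with positive and with negative powers of $\eta_\nu$.

\begin{lemma}\label{lem:ops}
For a fixed test germ $h$, and with $f=f(\nu)$,
\begin{equation}\label{eqn:burgers}
\partial_fJ_\nu[h]+\hbar\big[\cK,J_\nu[h]\big]=-\frac\hbar2\Res\frac{dh\ \no{J_\nu^2}}{dx_\nu^2}.
\end{equation}
At a vertex, for a test germ $h$ on $C_v$ and a polynomial $k$ in $X_{e'}^{-1}$,
\begin{equation}\label{eqn:vertex}
J_v[h+\rho^*k]\circ\sm=\sm\circ\big(J_{v'}[k+\rho_*h_+]\otimes1+1\otimes J_{v''}[h]\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\jmath=\sum\alpha_{-k}\eta_\nu^k$. We have $[\cK,\alpha_{-k}]=\frac k2\sum_{a+b=k}\no{\alpha_{-a}\alpha_{-b}}$, where $\alpha_0=0$. Thus $[\cK,\jmath\,dx_\nu]=\frac12d\no{\jmath^2}$. Since $\partial_fx_\nu=-y$, we also have $\partial_f(\jmath\,dx_\nu)=-d(y\jmath)$ and $\partial_f(y\,dx_\nu)=-\frac12d(y^2)$. Therefore
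\[
\partial_fJ_\nu+\hbar[\cK,J_\nu]=\frac\hbar2\,d\no{(\jmath-y/\hbar)^2},
\]
and integration by parts gives \eqref{eqn:burgers}.

For $k$ and $h_-$, equation \eqref{eqn:vertex} follows from $\Psi_Q(p_au)=p_{aQ}\Psi_Q(u)$ and \eqref{eqn:trace-y}. For $h_+$ it is the Leibniz rule. Indeed, for $a>0$ we have $\alpha_a\Psi_Q=Q\Psi_Q\alpha_{a/Q}$ and $\rho_*\eta_v^a=QX_{e'}^{a/Q}$ if $Q\mid a$, and both left sides vanish otherwise.
\end{proof}

Call a sequence $\nu_1,\dots,\nu_n$ \emph{admissible} if $\nu_j<\nu_k$ implies $j<k$. For such a sequence let
\[
G_n(h_1,\dots,h_n)=\langle J_{\nu_1}[h_1],\dots,J_{\nu_n}[h_n]\rangle^c,\qquad G_{g,n}=[\hbar^{2g-2+n}]G_n.
\]
We say that a meromorphic form $\omega$ on $\prod_jC_{\nu_j}$ \emph{represents} $G_{g,n}$ if
\[
G_{g,n}(h_1,\dots,h_n)=\oint h_1(z_1)\cdots h_n(z_n)\,\omega
\]
for all test germs. Here $\oint$ is the iterated residue, that is, the normalized integral over circles around the base points with radii $1\gg r_1\gg\dots\gg r_n$. Such a form is unique.

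We have two ways to move insertions.

\emph{Sliding.} Fix the edges of the insertions and their order on each edge. Then $G_n$ is defined for all complex values $f_j$ of the slopes $f(\nu_j)$, and each of its $\hbar$-coefficients is a polynomial in them. The derivative $\partial G_n/\partial f_j$ is obtained by replacing the $j$-th entry by the right side of \eqref{eqn:burgers}, and then applying \eqref{eqn:product}. Only finitely many terms of $\no{J_\nu^2}$ contribute, since it acts on polynomials of bounded degree.

\emph{Crossing a vertex.} Suppose that all insertions beyond a vertex lie at $v'$ or $v''$. They act on $1\otimes1$, so after normal ordering only the polar parts of their test germs contribute. By \eqref{eqn:vertex} they may then be replaced by the normally ordered product of the operators $J_v[\rho^*h_j]$. By Wick's theorem, normal ordering of operators at $\nu$ changes only the cumulant $G_2$ of two of them, from which it subtracts $\oint h_jh_k\beta_\nu$. Thus moving these insertions to $v$ and pulling back their test germs preserves $G_n$, unless $n=2$ and both insertions are moved.

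\subsection{Disk and annulus invariants}

\begin{proposition}\label{prop:unstable}
We have $G_n=\sum_{g\geq0}\hbar^{2g-2+n}G_{g,n}$ and $G_{0,1}=0$. The form $\omega_{0,2}$ represents $G_{0,2}$.
\end{proposition}
\begin{proof}
Let $M_1=\hbar\bC[[\hbar^2]]$ and $M_n=\hbar^{n-2}\bC[[\hbar^2]]$ for $n\geq2$. We claim that $G_n\in M_n$. By sliding, $\partial G_n/\partial f_j$ is a finite combination, with coefficients polynomial in $f_j$, of terms $\hbar G_{n+1}$, terms $\hbar G_aG_b$ with $a+b=n+1$, and $\hbar$ if $n=1$. These terms involve no new edges. Also $\hbar M_{n+1}$ and $\hbar M_aM_b$ lie in $M_n$. By Taylor's formula it therefore suffices to prove the claim, for all $n$, when the insertions on a given edge all have one chosen slope.

If all insertions are on the root edge, choose slope $0$. The correlator is then $\varepsilon(J[h_1]\cdots J[h_n]1)$, with $\eta=z$. The map $\varepsilon$ is multiplicative, and $y=\sum(1-q^k)z^k/k$. So $G_1\in M_1$, $G_2=\oint h_1h_2B_e$, and $G_n=0$ for $n>2$. Now enlarge the set of allowed edges, adding the two outgoing edges of one vertex at a time. On the new edges choose the initial slopes, and cross the vertex. This proves the claim.

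The same derivative formula now shows that $G_{0,2}$ is independent of the $f_j$. For two insertions on one edge $e$ it is represented by $B_e$, by induction on the edge: crossing a vertex gives exactly $B_{e''}=B_e$ and \eqref{eqn:B}. A single insertion crossing a vertex produces a trace, because $\Res(\rho^*h)\,\omega=\Res h\,\rho_*\omega$. This settles comparable labels. Incomparable labels can be moved to the points $v',v''$ of one vertex, and crossing it gives the trace of $B_e-\beta_v$.
\end{proof}

\subsection{Correlators as meromorphic forms}
Consider the points of $\prod_jC_{\nu_j}$ each of whose coordinates is the base point, except that a coordinate with label $o$ may also be $P_0$ or $P_1$. Call a meromorphic form \emph{tame} if near every such point its poles lie on the divisors $z_j=P_\sigma$ and $z_k=\rho(z_j)$, where $j\ne k$ and $\nu_j\leq\nu_k$. For equal labels $\rho$ is the identity. The forms $\omega_{0,2}$ and $\omega_{g,n}^{EO}$ are tame.

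\begin{proposition}\label{prop:forms}
For $2g-2+n>0$, $G_{g,n}$ is represented by a tame form $\tom_{g,n}(\bz_1,\dots,\bz_n)$. This form does not depend on the admissible ordering of its arguments, and it has no pole on $z_j=z_k$ if $\nu_j=\nu_k$.
\end{proposition}

We extend $\tom_{g,n}$ to all orderings by symmetry. We put $\tom_{0,1}=0$ and $\tom_{0,2}=\omega_{0,2}$, and define $\tOm_{g,n}$ from the $\tom$ in the same way as $\Omega_{g,n}$.

\begin{proof}
The second sentence follows from the first. Any two admissible orderings differ by exchanges of adjacent arguments with incomparable or equal labels. For incomparable labels the two radii can be exchanged without meeting a pole. For equal labels the commutator is a scalar, so the exchange does not affect $G_{g,n}$. The same Laurent series then converges on both sides of $r_j=r_{j+1}$. The domain of convergence of a Laurent series is logarithmically convex, so the two forms agree and are regular on $z_j=z_{j+1}$.

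For $\nu\in I_e$ put $\xi=dx_e/dy_e$ and $u=dy_e/dx_\nu=1/(\xi-f(\nu))$. Then
\begin{equation}\label{eqn:u}
\partial_fu=u^2,\qquad du=-u^2d\xi .
\end{equation}
We prove the first sentence with the following addition: for admissible sequences on given edges, $\tom_{g,n}$ is a polynomial in $u(\bz_1),\dots,u(\bz_n)$ whose coefficients are meromorphic forms independent of the labels. We use induction on $2g-2+n$, and then on the sum of the distances of the $n$ edges from the root edge.

First let every label be the initial point of its edge. If all labels are $o$, then $\tom_{g,n}=\omega^{EO}_{g,n}$ by Wick's theorem and Theorem \ref{thm:DKPSS}. Otherwise choose a vertex farthest from the root among those with an insertion beyond it, and cross it. By the second induction the resulting cumulant is represented by a tame form, which has no poles between the moved variables. Its trace in these variables is tame and represents $G_{g,n}$.

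Next slide the labels to their actual positions, in the order $\nu_n,\dots,\nu_1$, so that the sequence stays admissible. By \eqref{eqn:burgers} and \eqref{eqn:product}, $\partial G_{g,n}/\partial f_j$ is represented by
\begin{equation}\label{eqn:flow}
d_{z_j}\left(\frac{\tOm_{g,n-1}(\bz_j,\bz_j;\bz_{N\setminus j})}{2\,dx_{\nu_j}(z_j)^2}\right).
\end{equation}
Here the first induction gives regularity on the diagonal, which allows us to identify the two arguments termwise in the Laurent series. Normal ordering accounts for the subtraction of $\beta_\nu$ in $\omega_{0,2}(\bz,\bz)$.

The numerator of \eqref{eqn:flow} is a polynomial in the $u(\bz_k)$. Indeed, restriction to the diagonal introduces only derivatives of $u$, which are polynomials in $u$ by \eqref{eqn:u}. Also $\omega_{0,2}(\bz,\bz)$ is a form independent of $\nu$ plus
\[
\frac1{12}dx_\nu^2-\frac16\Big(\xi''u-\frac32\xi'^2u^2\Big)dy_e^2,
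\]
where primes are derivatives in $y_e$. We may omit the first term, since it contributes nothing to \eqref{eqn:flow}. Now $dx_\nu^{-2}=u^2dy_e^{-2}$ and $u^2=\partial_fu$. So the integral of \eqref{eqn:flow} in $f_j$ is again a polynomial in the $u(\bz_k)$. It is tame because the integrand is, $dx_\nu^{-2}$ being holomorphic near the base point uniformly in $\nu$.
\end{proof}

\subsection{Matching the recursions}
Fix $\nu_0\in T$ and a test germ $h_0$ on $C_{\nu_0}$. Define test germs $\varphi_\nu$, modulo constants, by
\begin{equation}\label{eqn:phi}
d\varphi_\nu(z)=-\oint_{z_0}h_0(z_0)\,\omega_{0,2}(\bz_0,(\nu,z)).
\end{equation}
If $\nu<\nu_0$, the circle is small compared with $z$. Otherwise $z$ is small compared with the circle, and then $\varphi_\nu$ is holomorphic. At $\nu_0$ we use both prescriptions, which gives a value before $\nu_0$ and a value after it.

\begin{lemma}\label{lem:green}
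The germ $\varphi_\nu$ is constant along each edge, except that it drops by $h_0$ at $\nu_0$. Its initial value $\varphi_o$ is a polynomial in $z^{-1}$. At each vertex
\[
J_v[\varphi_v]\circ\sm=\sm\circ\big(J_{v'}[\varphi_{v'}]\otimes1+1\otimes J_{v''}[\varphi_{v''}]\big).
\]
\end{lemma}
\begin{proof}
The drop comes from the residue at $z_0=z$. For any test germ $h$ we have $-\Res_{z_0}h(z_0)\beta_\nu(z_0,z)=dh_-(z)$. The same formula in the coordinate $z$ shows that $\varphi_o$ is the polar part of $\rho^*h_0$ in $z$.

If $\nu_0$ is not beyond the vertex, then $\varphi_v$ is holomorphic, $\varphi_{v'}=\rho_*\varphi_v$ and $\varphi_{v''}=\varphi_v$. Apply \eqref{eqn:vertex} with $k=0$.

Otherwise let $\tilde h$ be the pullback of $h_0$ to $C_v$. Define a holomorphic germ $r$ by $dr=-\Res_{z_0}\tilde h\,(B_e-\beta_v)$, so that $\varphi_v=\tilde h_-+r$. If $\nu_0\geq v''$, then $\varphi_{v''}=\varphi_v$ and $\varphi_{v'}=\rho_*r$, and we again take $k=0$. If $\nu_0\geq v'$, let $k$ be the polar part of the pullback of $h_0$ to $C_{v'}$. Then $\tilde h_-=\rho^*k$ and $\varphi_{v''}=r$, and \eqref{eqn:B} gives $\varphi_{v'}=k+\rho_*r$. Apply \eqref{eqn:vertex} with $h=r$.
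\end{proof}

\begin{lemma}\label{lem:root}
For $2g-1+n>0$ and with $\varphi_o$ inserted at $o$,
\[
G_{g,n+1}(\varphi_o,h_1,\dots,h_n)=\oint h_0\cdots h_n\sum_\sigma\Res_{z\to P_\sigma}\sK(\bz_0,z)\,\tOm_{g,n}((o,z),(o,\bar z);\bz_N).
\]
\end{lemma}
\begin{proof}
For a polynomial $\varphi$ in $z^{-1}$ put
\[
\kappa_\varphi(z)=-\frac{\varphi(z)-\varphi(\bar z)}{2(y(z)-y(\bar z))\,dx_o(z)}=\Res_{w\to0}\varphi(w)\,\sK((o,w),z).
\]
We claim that for $U\in\Lambda$ the $\hbar$-coefficients of $\varepsilon_o(J_o(z)J_o(z')U)$ are expansions of rational forms, and that
\begin{equation}\label{eqn:rootward}
\varepsilon_o(J_o[\varphi]U)=\hbar\sum_\sigma\Res_{z\to P_\sigma}\kappa_\varphi(z)\,\varepsilon_o(J_o(z)J_o(\bar z)U).
\end{equation}
By linearity we may take $U=J_o[h_1']\cdots J_o[h_m']1$, and it suffices to check the claim for cumulants. The stable cumulants are represented by the $\omega^{EO}$, and for them \eqref{eqn:rootward} is the Eynard-Orantin recursion. The unstable terms on the left vanish. Indeed $G_{0,1}=0$, and $G_{0,2}(\varphi,h')$ is the residue of $\varphi$ times an element of $z^{-2}\bC[z^{-1}]dz$.

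Now apply \eqref{eqn:rootward} to the vectors $U$ produced by the tree from the subsets of the insertions $J_{\nu_j}[h_j]$, and pass to cumulants using \eqref{eqn:product}. The rational form on the right is the iterated residue $\oint h_1\cdots h_n\tOm_{g,n}((o,z),(o,z');\bz_N)$, because the two have the same expansion at the base point. By tameness, this iterated residue commutes with the residue at $P_\sigma$. Finally $\kappa_{\varphi_o}=\oint_{z_0}h_0\,\sK(\bz_0,z)$ by \eqref{eqn:phi}.
\end{proof}

\begin{theorem}[Mirror theorem for iterated torus links]\label{thm:main}
For every cabling tree and generic $q$, the recursion \eqref{eqn:rec} is well defined and produces symmetric meromorphic forms $\omega_{g,n}$ on $C_{\nu_1}\times\dots\times C_{\nu_n}$. For all $g\geq0$, $n\geq1$ and all leaves $l_1,\dots,l_n$,
\[
F_{g,n}^{l_1,\dots,l_n}(\eta_1,\dots,\eta_n)=W_{g,n}(\eta_1,\dots,\eta_n).
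\]
\end{theorem}
\begin{proof}
We show that the $\tom$ satisfy \eqref{eqn:rec}. It then follows by induction that $\omega=\tom$. Let $2g-1+n>0$, fix labels $\nu_0,\dots,\nu_n$ and test germs $h_0,\dots,h_n$, and put
\[
\Phi(\nu)=[\hbar^{2g-1+n}]\,\langle J_\nu[\varphi_\nu],J_{\nu_1}[h_1],\dots,J_{\nu_n}[h_n]\rangle^c .
\]
Passing one of the insertions at $\nu_1,\dots,\nu_n$ does not change $\Phi$, since the commutator is a scalar. By Lemma \ref{lem:green}, $\Phi$ drops by $\oint h_0\cdots h_n\tom_{g,n+1}$ at $\nu_0$, and $\Phi(v)=\Phi(v')+\Phi(v'')$ at each vertex. At a leaf the final value of $\Phi$ is zero, because $\varphi$ is holomorphic there and $J[\varphi]$ acts on $1$. Summing over the edges gives
\begin{equation}\label{eqn:SD}
\oint h_0\cdots h_n\,\tom_{g,n+1}=\Phi(o)+\int_T\frac{\partial\Phi}{\partial f}\,df .
\end{equation}

By Lemma \ref{lem:root}, $\Phi(o)$ is the pairing of $h_0\cdots h_n$ with the first line of \eqref{eqn:rec}. By \eqref{eqn:flow}, integration by parts and \eqref{eqn:phi},
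\[
\frac{\partial\Phi}{\partial f}(\nu)=\oint h_0\cdots h_n\,\frac{\omega_{0,2}(\bz_0,\bz)\,\tOm_{g,n}(\bz,\bz;\bz_N)}{2\,dx_\nu(z)^2}
\]
for $\nu\notin\{\nu_0,\dots,\nu_n\}$, where the circles of $z,z_0,\dots,z_n$ are in an admissible order. Integrate over $z$ first. By tameness, the poles near the base point are the points of $\rho^{-1}(z_j)$ with $\nu<\nu_j$, and the points $\rho(z_j)$ with $\nu_j<\nu$. The former lie inside the circle of $z$ and the latter outside. So the $z$-integral is the sum of the residues at $S_\nu$. Thus \eqref{eqn:SD} says that the two sides of \eqref{eqn:rec} have the same Laurent coefficients.

Now let the labels be leaves. Distinct leaves are incomparable, so for $2g-2+n>0$ the form $\omega_{g,n}$ is holomorphic at the base point by Proposition \ref{prop:forms}. So is $\omega_{0,2}-\delta_{l_1l_2}\beta_{l_1}$, and $\beta_l$ pairs to zero with two polar test germs. Since
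\[
p_k=J_l[\eta_l^{-k}]+\hbar^{-1}\Res\,\eta_l^{-k}y\,dx_l,
\]
the theorem follows from \eqref{eqn:F} and Propositions \ref{prop:unstable} and \ref{prop:forms}.
\end{proof}

\begin{remark}\label{rem:torus}
For the $(P,Q)$ torus knot with the torus framing, take $f=P/Q$ on the root edge and $f=0$ on the cable edge. The second line of \eqref{eqn:rec} vanishes, and $\omega_{g,n}=\rho_*^{\otimes n}\omega_{g,n}^{EO}$ for $2g-2+n>0$. So $F_{g,n}$ is $Q^n$ times the part of $\int\!\cdots\!\int\omega^{EO}_{g,n}$ whose degree in each $\eta_o(z_j)$ is divisible by $Q$. Up to sign conventions, this is the formula of \cite{FZ}.
\end{remark}

\section{The range of the Eynard-Orantin recursion}\label{sec:sharp}

A function of three variables has \emph{finite rank} if it is a finite sum of products of a function of the first variable and a function of the other two.

\begin{theorem}\label{thm:sharp}
Let $K$ be a nontrivial framed iterated torus knot, and let $q$ be transcendental. Then $F_{0,3}$ has finite rank if and only if $K$ is a torus knot with the torus framing.
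\end{theorem}

\subsection{The three-point function}
Write $K=K_r$, where $K_0$ is the unknot and $K_k$ is the cable of $K_{k-1}$ with slope $\ell_{k-1}=P_k/Q_k$. Discarding trivial cablings, we may assume that all $Q_k\geq2$ and $|P_1|\geq2$. The mirror image inverts $A$ and $e^\hbar$, so we may assume $P_1\geq2$. Let $\ell_r\in\bZ$ be the framing of $K$ relative to its torus framing.

Number the edges from the root to $K$ by $0,\dots,r$. Take $f=\ell_0$ on the root edge. On the edge $k\geq1$ the slope runs from $0$ to $\ell_k$. Put $x_k^+=x_k-\ell_ky_k$. Since $\int_0^{\ell_k}(dx_k-f\,dy_k)^{-2}df=\ell_k/(dx_k\,dx_k^+)$, the recursion gives at the leaf
\begin{equation}\label{eqn:03}
\begin{gathered}
\omega_{0,3}=\rho_*^{\otimes3}\omega^{EO}_{0,3}+\sum_{k=1}^r\ell_k\,\rho_*^{\otimes3}\Theta_k,\\
\Theta_k=\sum_{\mathrm{cyclic}}d_{z_1}\frac{B_k(z_1,z_2)B_k(z_1,z_3)}{dx_k(z_1)\,dx_k^+(z_1)},\qquad
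\omega^{EO}_{0,3}=-\sum_\sigma\Res_{z\to P_\sigma}\frac{\prod_jB_0(z,z_j)}{dx_0^+\,dy_0}.
\end{gathered}
\end{equation}
The coefficients of $F_{0,3}$ lie in $\bQ[q]$, and a bound on the rank is the vanishing of certain minors. So a bound which holds for generic $q$, or for one transcendental $q$, holds for all $q$. If $r=1$ and $\ell_1=0$, the rank is at most $2$ by \eqref{eqn:03}. To prove the converse we let $t=1-q$ tend to $0$.

\subsection{Degeneration of the curves}
We use two families of points on $C_k$.

For $X$ in a compact subset of $\bC\setminus\{1\}$ and small $t$, the inverse of the coordinate $X_k$ continues to a point $s_k(X)\in C_k$ at which
\[
y_k=\frac{tX}{1-X}+O(t^2).
\]
This is clear for $k=0$. If it holds for $k$, then $x_k^+-x_k=O(t)$, so the same points can be written as $s_k^+(\eta)$ with $\eta=e^{x_k^+}$. The divisor $s_{k+1}(X)=\sum_{\eta^{Q_{k+1}}=X}s_k^+(\eta)$ then has the required property.

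The curve $C_0$ has the equation $aa'=t$, where $a=Y_0-1$ and $a'=X_0^{-1}-1$. For small $(a,a')$ let $\tau_0$ be the corresponding point, and define
\begin{equation}\label{eqn:tau}
\tau_{k+1}=\tau_k+\sum_{\zeta^{Q_{k+1}}=1,\ \zeta\neq1}s_k^+\big(\zeta e^{x_k^+(\tau_k)}\big).
\end{equation}
Inductively, $x_k$ and $y_k$ have branches along $\tau_k$ which are holomorphic in $(a,a')$ and vanish at the origin. For fixed $a'\neq0$ and small $t$ we have $\tau_k=s_k(e^{x_k})$, and hence $\tau_{k+1}=s_{k+1}(e^{x_{k+1}})$. The annulus $aa'=t$ is connected, so the divisor \eqref{eqn:tau} gives a point of $C_{k+1}$ on the whole annulus.

Now fix a small $a\neq0$ and let $t\to0$. Put
\[
m_k=Q_{k+1}\cdots Q_r,\qquad\phi_0=0,\qquad R_k=Q_k\phi_{k-1}+P_k,\qquad\phi_k=Q_kR_k.
\]
The integer $R_k$ is prime to $Q_k$, hence nonzero. Let $2\pi\sqrt{-1}\,w$ be the limit of $y_r(\tau_r)$. It is a local coordinate which can replace $a$. From \eqref{eqn:tau} we get $y_k(\tau_k)\to2\pi\sqrt{-1}\,m_kw$ and
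\begin{equation}\label{eqn:psi}
x_k+\phi_ky_k=t\,\psi_k(w)+O(t^2)\quad\text{along }\tau_k,
\end{equation}
where, writing $E(w)=e^{2\pi\sqrt{-1}w}$,
\[
\psi_0=\frac{-1}{E(m_0w)-1},\qquad
\psi_k=Q_k\psi_{k-1}+R_k\sum_{\zeta^{Q_k}=1,\ \zeta\neq1}\frac{\zeta E(-R_km_kw)}{1-\zeta E(-R_km_kw)}.
\]
Each $\psi_k$ is meromorphic on $\bC$ and has a pole at $0$, so it is not constant.

For an integer $n\neq0$ let $\delta_n$ be the indicator function of $\frac1n\bZ$. Define
\[
\chi_0=\delta_{m_0},\qquad\chi_k=\chi_{k-1}+\delta_{R_km_k}-\delta_{Q_kR_km_k},\qquad
b_k(w)=\sum_{u\in\bQ}\frac{\chi_k(u)}{(w-u)^2}.
\]
The function $\chi_k$ is even and has period $1/m_k$. We have $\chi_k(0)=1$ and $\chi_k\leq\chi_{k-1}$. Since $\chi_1(1/(Q_1P_1m_1))=-1$, every $\chi_k$ with $k\geq1$ takes a negative value.

\begin{lemma}\label{lem:limit}
Let $\beta(X_1,X_2)=dX_1dX_2/(X_1-X_2)^2$. As $t\to0$, the form $B_k$ tends to $\beta$ at two generic points of type $s_k$, to $0$ at one point of each type, and to $b_k(w_1-w_2)\,dw_1dw_2$ at two generic points of type $\tau_k$.
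\end{lemma}
\begin{proof}
For $k=0$ use $B_0=\beta(X_0,X_0')=\beta(Y_0,Y_0')$, where primes denote values at the second point. For the step from $k-1$ to $k$, put $Q=Q_k$ and $\beta^{(Q)}=\beta(\eta_1^Q,\eta_2^Q)=\sum_{\zeta^Q=1}\beta(\eta_1,\zeta\eta_2)$. In the three cases, $(\rho_*\otimes\rho_*)B_{k-1}$ tends to
\[
Q\beta^{(Q)},\qquad(Q-1)\beta^{(Q)},\qquad b_{k-1}\,dw_1dw_2+\beta(\eta_1,\eta_2)+(Q-2)\beta^{(Q)}.
\]
Subtract $(Q-1)\beta^{(Q)}$. In the last case $\eta=E(-R_km_kw)$, and we use
\[
\beta(E(nw_1),E(nw_2))=\sum_u\frac{\delta_n(u)\,dw_1dw_2}{(w_1-w_2-u)^2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}
Suppose that $F_{0,3}$ has finite rank and that $(r,\ell_r)\neq(1,0)$. The rank bound is the vanishing of determinants of values of $\omega_{0,3}$. It is therefore preserved by analytic continuation and by limits. A meromorphic function of finite rank on $\bC^3$ has no pole along a plane $w_1-w_2=u$. We will produce such a pole.

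Evaluate \eqref{eqn:03} at three generic points of type $\tau_r$. Above each of them, $C_k$ has one point of type $\tau_k$, and all the others are of type $s_k$. The Eynard-Orantin term tends to $0$. Indeed, at $P_\sigma$ we have $a^2\sim t/\ell_0$, so $d^2x_0^+/da^2$ has order $t^{-1/2}$, while $B_0(P_\sigma,\cdot)/da$ stays bounded at points of both types. By Lemma \ref{lem:limit}, $\Theta_k$ tends to $0$ at triples containing both types. At three points of type $s_k$ its limit is proportional to the sum of all residues of $X^2dX/\prod_j(X-X_j)^2$, which is $0$. Only the points $\tau_k$ contribute. Write $w_{ij}=w_i-w_j$.

\emph{Case 1: $\phi_r+\ell_r\neq0$.} For $k<r$ we have $\phi_k+\ell_k=R_{k+1}/Q_{k+1}\neq0$. By \eqref{eqn:psi}, the limit of $\omega_{0,3}/dw_1dw_2dw_3$ is a nonzero constant times
\[
\sum_{k=1}^rc_k\sum_{\mathrm{cyclic}}\partial_{w_1}\big(b_k(w_{12})b_k(w_{13})\big),\qquad
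c_k=\frac{\ell_k}{m_k^2\phi_k(\phi_k+\ell_k)}.
\]
The coefficient of $(w_{12}-u)^{-3}$ is $-2\sum_kc_k\chi_k(u)\big(b_k(w_{23}+u)-b_k(w_{23})\big)$. It must vanish, so
\begin{equation}\label{eqn:cond}
\sum_{j=1}^rc_j\,\chi_j(u)\big(\chi_j(w+u)-\chi_j(w)\big)=0\qquad\text{for all }u,w\in\bQ.
\end{equation}
Since $(r,\ell_r)\neq(1,0)$, there is a largest $k\geq1$ with $c_k\neq0$. Put $d=1/(Q_km_k)$ and $\Gamma=\frac1{R_km_k}\bZ$. Then $d\notin\Gamma$, and $d$ is a period of every $\chi_j$ with $j<k$. Hence
\[
D(w):=\chi_k(w)-\chi_k(w+d)=\delta_{R_km_k}(w)-\delta_{R_km_k}(w+d),
\]
and $D(w)=1$ exactly when $w\in\Gamma$. Subtracting \eqref{eqn:cond} at $w=d$ from \eqref{eqn:cond} at $w=0$ gives $\chi_k(u)(D(u)-1)=0$. So $\chi_k$ is supported on $\Gamma$. Choose $u$ with $\chi_k(u)<0$. Then $u\in\Gamma$, so $\chi_k(u+d)=\chi_k(u)-1\neq0$. But $u+d\notin\Gamma$, a contradiction.

\emph{Case 2: $\phi_r+\ell_r=0$.} Now $x_r^+=t\psi_r+O(t^2)$. The limit of $t\,\omega_{0,3}/dw_1dw_2dw_3$ is a nonzero constant times
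\[
\sum_{\mathrm{cyclic}}\partial_{w_1}\frac{b_r(w_{12})b_r(w_{13})}{\psi_r'(w_1)}.
\]
Choose $u$ with $\chi_r(u)<0$. The absence of a triple pole on $w_{12}=u$ means that
\[
\frac{b_r(w_{23}+u)}{\psi_r'(w_2+u)}=\frac{b_r(w_{23})}{\psi_r'(w_2)}.
\]
The variables $w_2$ and $w_{23}$ are independent, so $\chi_r(w+u)=c\,\chi_r(w)$ for a constant $c$. Taking $w=0$ gives $c=\chi_r(u)<0$. Summing over $w\in\bQ/\bZ$ then gives $\sum\chi_r=0$. But
\[
\sum\chi_r\leq\sum\chi_1=m_1(Q_1+P_1-Q_1P_1)<0 .
\]
This contradiction completes the proof.\qed

\end{document}
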